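\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand\be{\begin{equation}}
\newcommand\ee{\end{equation}}
\def\proof{\noindent\emph{Proof: }}
\begin{document}

\title{Area and index of embedded constant mean curvature hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Morse index bounds the total mean curvature of a constant
mean curvature boundary in any closed Riemannian manifold, in every dimension
and with the optimal exponent. We also answer do Carmo's question for properly
embedded hypersurfaces in manifolds of bounded geometry and nonnegative Ricci
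curvature, and for anisotropic mean curvature in Euclidean space.
\end{abstract}

Let $N^{n+1}$, $n\geq 2$, be a complete connected Riemannian manifold of
\emph{bounded geometry}. This means that the injectivity radius is positive and
that the curvature tensor and each of its covariant derivatives are bounded, as
happens in any closed manifold. For a hypersurface $\Sigma$ with unit normal
$\nu$ we write $A=-\nabla\nu$ and $H=\tr A$. When $H$ is constant, the second
variation is
$$
Q(\varphi)=\int_\Sigma|\nabla\varphi|^2-(|A|^2+\Ric_N(\nu))\varphi^2 .
$$
We call $\Sigma$ \emph{stable} in an open set if $Q(\varphi)\geq0$ for all
$\varphi$ with compact support there. The \emph{index} $\Ind(\Sigma)$ is the
supremum of the dimensions of spaces of compactly supported functions on which
$Q$ is negative definite. Imposing the volume constraint changes it by at most
one. Finite index implies stability outside a compact set.

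An \emph{$H$-boundary} is a smooth properly embedded hypersurface
$\Sigma=\partial E$, where the open set $E$ lies on exactly one side of $\Sigma$
and the mean curvature for the normal pointing into $E$ is a constant $H>0$.
We do not require $\Sigma$ to be connected.

Chern \cite{Ch} and Flanders \cite{Fl} showed that an entire graph of constant
mean curvature in $\R^{n+1}$ is minimal. Proving that $H=0$ is also a step in the
rigidity theorem of Dajczer and de Lira \cite{DL} for entire Killing graphs. Such
a graph bounds a region, and it is stable because the normal component of the
Killing field is a positive Jacobi field \cite{FR}. One would like to know what
these two properties imply when there is neither a graph nor a Killing field. The
difficulty is that the area is then no longer under control.

In a closed ambient manifold the question is whether the index controls the area.
For surfaces in three-manifolds such bounds were obtained by Bourni, Sharp and
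Tinaglia \cite{BST} and by Saturnino \cite{Sa}. In higher dimensions, the
compactness theory of \cite{BST} takes an area bound as a hypothesis. Our main
result supplies that bound in every dimension, with no sign condition on the
curvature of $N^{n+1}$.
\vspace{1.5ex}

Unless stated otherwise, $C$, $c$ and $r_0$ are positive constants that depend
only on $n$ and on the bounds for the geometry of $N^{n+1}$. In particular, they
do not depend on $H$.

\begin{theorem}\label{main}
Let $N^{n+1}$ have bounded geometry and let $\Sigma=\partial E$ be an
$H$-boundary with $\Vol(E)$ and $\Ind(\Sigma)$ finite. Then
$$
H\,\Area(\Sigma)\leq C\,\Vol(E)
+C\,\Vol(E)^{\frac{n-1}{n+1}}\,\Ind(\Sigma)^{\frac{2}{n+1}} .
$$
In particular, if $N^{n+1}$ is closed there is a constant $C(N)$ such that every
$H$-boundary satisfies
$$
H\,\Area(\Sigma)\leq C(N)\,(1+\Ind(\Sigma))^{\frac{2}{n+1}} .
$$
\end{theorem}

Thus, for $H$-boundaries with $H$ fixed, a bound on the area follows from a bound
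on the index and need not be assumed in compactness theorems. The next example
shows that the exponent is optimal and that the hypotheses are needed.

\begin{example}{\em
In $\R^{n+1}/\mathbb{Z}^{n+1}$ take $j^{n+1}$ disjoint balls of radius $1/4j$.
Their boundary has index $j^{n+1}$, and $H\,\Area$ is a constant multiple of $j^2$.
In the same torus, unions of parallel slabs have stable minimal boundaries of
arbitrarily large area.

Now let $N^{n+1}$ contain $T^n\times[0,1]$ with the metric $dt^2+e^{2t}g_0$, where
$g_0$ is flat. Each slice has mean curvature $n$ and satisfies
$|A|^2+\Ric_N(\nu)=0$, so it is stable. Finite coverings of one slice show that
embeddedness cannot be dropped. Unions of many slices show that the mean curvature
vector must point into $E$ on every component.
}\end{example}

In the noncompact case, do Carmo \cite{dC} asked whether a complete stable
hypersurface of constant mean curvature in $\R^{n+1}$ must be minimal. Positive
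answers in low dimensions, some of them in curved ambient spaces, are given in
\cite{Si,LR,Cg,ENR,CHL,Mi,Wa}. For arbitrary $n$, Ilias, Nelli and Soret \cite{INS}
treated properly embedded hypersurfaces with bounded second fundamental form.
Recently Niu \cite{Ni} settled the properly embedded case in $\R^{n+1}$ without
that bound. We prove the Riemannian statement.

\begin{theorem}\label{open}
Let $N^{n+1}$ have bounded geometry and $\Ric_N\geq-nK$ with $K\geq0$. Let $\Sigma$
be a connected, noncompact, two-sided, properly embedded hypersurface of constant
mean curvature $H$ that is stable outside a compact set. Then
$$
H^2\leq n^2(1+n/4)K .
$$
In particular, if $\Ric_N\geq0$ then $\Sigma$ is minimal.
\end{theorem}

This applies whenever $\Sigma$ has finite index, or is transverse to a Killing field
outside a compact set. For $N^{n+1}=\R^{n+1}$ it is Niu's theorem, and we claim no
priority for that case or for the Euclidean form of any step leading to it. The
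order $n^3$ of the bound is correct, as the classical tubes show; see \cite{GMM} for
recent work on stability in hyperbolic space.

\begin{example}{\em
The tube of radius $t$ about a totally geodesic $\mathbb{H}^k\subset\mathbb{H}^{n+1}$,
$2\leq k<n$, has $H=k\tanh t+(n-k)\coth t$ and
$$
|A|^2+\Ric_N(\nu)=\frac{n-k}{\sinh^2t}-\frac{k}{\cosh^2t}\cdot
$$
Its spectrum begins at $(k-1)^2/4\cosh^2t$. Hence it is stable exactly when
$(k+1)^2\tanh^2t\geq4(n-k)$. For $n=3j$, $k=2j$ and $\tanh t=2\sqrt j/(2j+1)$ we get
a stable tube with $H^2>n^3/27$.
}\end{example}

In Euclidean space we go further and dispense with the equation. Let $F$ be a smooth
even function on $\R^{n+1}\setminus\{0\}$, homogeneous of degree one, and let
$H_F=\tr(D^2F(\nu)A)$ be the anisotropic mean curvature. If $F$ is the Euclidean
norm, then $H_F=H$.

\begin{theorem}\label{aniso}
Let $\Sigma\subset\R^{n+1}$ be a connected, noncompact, properly embedded hypersurface
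with $H_F\geq h$ for a constant $h>0$. Then there is no $\delta>0$ such that
\be\label{delta}
\delta\int_\Sigma|A|^2\varphi^2\leq\int_\Sigma|\nabla\varphi|^2
\ee
for all compactly supported $\varphi$ that vanish on some fixed compact set.
\end{theorem}

For constant $H$ and bounded $A$, a result of this type is in \cite{NP}. Suppose that
$F$ is positive and that $D^2F(\nu)$ is positive definite on $\nu^\perp$. The second
variation for $F$ is then
$\int D^2F(\nu)(\nabla\varphi,\nabla\varphi)-\tr(D^2F(\nu)A^2)\varphi^2$, so finite
index implies (\ref{delta}) outside a compact set. Therefore a connected properly
embedded hypersurface of finite index with $H_F$ a nonzero constant is compact, and by
the Alexandrov theorem of \cite{HLMG} it is a Wulff shape up to translation and
homothety. We make no claim about immersed hypersurfaces, or about Theorem \ref{open}
without bounded geometry.
\vspace{1.5ex}

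Theorems \ref{main} and \ref{open} rest on the local estimate below. Its proof uses
the curvature of the largest inscribed ball, a two-point function due to Andrews
\cite{An}. Differential inequalities for it were found by Andrews and Li \cite{AL} and
by Brendle \cite{B1}, who also treated Riemannian ambient spaces \cite{B2}. We derive
the version we need, in which the error terms are uniform as $H\to0$, and insert it in
the stability inequality in the manner of Schoen, Simon and Yau \cite{SSY}. Theorem
\ref{aniso} needs a different argument, given at the end. Throughout, $B_r(p)$ is a
geodesic ball of the ambient space.

\begin{theorem}\label{est}
Let $N^{n+1}$ have bounded geometry and let $r\leq r_0$. If an $H$-boundary
$\Sigma=\partial E$ is stable in $B_{2r}(p)$, then
$$
H\,\Area(\Sigma\cap B_r(p))\leq\frac{C}{r^2}\,\Vol(E\cap B_{3r}(p))\leq Cr^{n-1}.
$$
\end{theorem}

\proof We take $r_0\leq1$ small. The symbol $O(a)$ stands for a quantity of norm at
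most $Ca$, and $\nabla$, $\Delta$ refer to $\Sigma$.

For points $x,y\in N^{n+1}$ at distance $d\leq r_0$, set
$$
w=w(x,y)=\exp_x^{-1}y,\qquad \sigma=|w|^2/2 .
$$
Let $P$ be parallel transport from $y$ to $x$. In normal coordinates centered at a
point, $w(x,y)-(y-x)$ vanishes to third order at the origin and the metric is Euclidean
to first order. Hence the covariant derivatives of $w$ on $N\times N$ satisfy
\be\label{dw}
\bar\nabla_{(X,Y)}w=PY-X+O(d^2(|X|+|Y|)),\qquad\bar\nabla^2w=O(d).
\ee
For $a,b\in T_xN$ of length at most $r_0$ we also have
\be\label{hinge}
\mathrm{dist}(\exp_xa,\exp_xb)^2=|a-b|^2+O(|a|^2|b|^2).
\ee
Indeed, the difference of the two squares vanishes to second order along $a=0$ and
along $b=0$.

We first fix an exponent. Since $H$ is constant, the Codazzi equation gives
$\nabla A=S+O(1)$ with $S$ totally symmetric and trace-free. A nonzero $S$ of this kind
is never of the form $v\otimes B$. In fact, symmetry would make it a multiple of
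$v\otimes v\otimes v$, which is not trace-free. So the Cauchy--Schwarz inequality for
the contraction of $S$ with a unit symmetric $2$-tensor is strict, and uniformly so by
compactness. Thus there is $\theta=\theta(n)\in(0,1/10]$ with
$$
|\nabla A|^2\geq(1+\theta)|\nabla|A||^2-C
$$
where $A\neq0$. Simons' identity $\Delta A=HA^2-|A|^2A+O(1+|A|)$ then yields
\be\label{simons}
\Delta|A|+|A|^3\geq\theta\frac{|\nabla|A||^2}{|A|}-H|A|^2-C|A|
\quad\mbox{where}\quad|A|\geq1 .
\ee

For $x\in\Sigma$ and $y\neq x$ define
$$
k(x,y)=\frac{\<w,\nu(x)\>}{\sigma},\qquad
\mu(x)=\sup\{k(x,y):y\in\Sigma,\ 0<\mathrm{dist}(x,y)\leq r\},
$$
and consider the functions
$$
f=\max\{\mu,\,2|A|,\,f_0\},\qquad g=f^{1-\theta},
\qquad\mbox{where}\quad f_0=\frac{6}{\theta}\Big(H+\frac1r\Big).
$$

Fix $x_0\in\Sigma$. Since $\Sigma$ is embedded, $k(x,y)\leq|A|(x_0)+1$ when
$x,y\in\Sigma$ are both close to $x_0$, whereas $f\geq|A|+f_0/2\geq|A|+30$. Also
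$k\leq2/d\leq f_0$ when $d\geq r/2$. Hence, near $x_0$, we may replace $\mu$ in the
definition of $f$ by the maximum of $k(\cdot,y)$ over a fixed compact subset of
$\Sigma\setminus\{x_0\}$. It follows that $f$ and $g$ are locally Lipschitz and
semiconvex. Moreover, wherever $f>\max\{2|A|,f_0\}$, the supremum $\mu$ is attained at a
point $y$ with $0<d<r/2$.

We claim that
\be\label{claim}
\Delta g+|A|^2g\geq\Big(cHf-\frac{C}{r^2}\Big)g
\ee
in the sense of distributions. By semiconvexity, it suffices to check this at a point
$x$ where $f$ is twice differentiable. There we may use any smooth function that touches
$f$ from below, since it has the same gradient and no larger Laplacian. Note that
\be\label{chain}
\frac{\Delta g}{g}+|A|^2=(1-\theta)\Big(\frac{\Delta f}{f}+|A|^2
-\theta\frac{|\nabla f|^2}{f^2}\Big)+\theta|A|^2 .
\ee

If $f(x)=f_0$, then $x$ is a minimum of $f$, and the left side of (\ref{chain}) is at
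least $|A|^2\geq H^2/n$. Since $Hf_0\leq C(H^2+r^{-2})$, we obtain (\ref{claim}).

If $f(x)=2|A|(x)>f_0$, then (\ref{simons}) shows that (\ref{chain}) is at least
$$
-Hf/2-C+\theta f^2/4\geq Hf-C,
$$
because $\theta f\geq6H$. Again (\ref{claim}) holds.

It remains to consider the case $f(x)=\mu(x)>\max\{2|A|(x),f_0\}$. Let $y\in\Sigma$
realize $\mu=\mu(x)$ and write $\nu=\nu(x)$. We have
\be\label{sizes}
\<w,\nu\>=\mu\sigma,\qquad|\nu-\mu w|=1,\qquad\mu d\leq2,\qquad Hd\leq1,\qquad\mu\geq1 .
\ee
The set $U=\{z:k(x,z)>\mu\}$ is the image under $\exp_x$ of the open ball with center
$\nu/\mu$ and radius $1/\mu$. It is connected, it misses $\Sigma$, and it contains
$\exp_x(t\nu)$ for small $t>0$. Hence $U\subset E$, and so $\nu(y)$ is the inner normal
of $\partial U$ at $y$. This is the only point in the proof of (\ref{claim}) where we use
that $\Sigma$ bounds. Computing the gradient of $\<w,\nu\>-\mu\sigma$ in $y$ by means of
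(\ref{dw}), we find
\be\label{normal}
P\nu(y)=\nu-\mu w+O(d^2).
\ee

Let $\{e_i\}$ be an orthonormal basis of $T_x\Sigma$ with $Ae_i=\lambda_ie_i$, and put
$t_i=\<w,e_i\>$. The reflection $v\mapsto v-\<v,w\>w/\sigma$ sends $\nu$ to $\nu-\mu w$.
By (\ref{normal}) there is a linear isometry $T\colon T_x\Sigma\to T_y\Sigma$ with
$$
PTe_i=e_i-t_iw/\sigma+O(d^2).
$$
Using the exponential maps of $\Sigma$, define
$Y=\exp^\S_y\circ\,T\circ(\exp^\S_x)^{-1}$ near $x$, where the superscript $\S$ marks
maps intrinsic to $\Sigma$. We now regard $w$, $\sigma$, $u=\<w,\nu\>$ and $k=u/\sigma$ as
functions on $\Sigma$ by evaluating them at $(x',Y(x'))$. Then $k$ is smooth and touches
$f$ from below at $x$. All derivatives below are taken at $x$.

The map $Y$ sends geodesics of $\Sigma$ through $x$ to geodesics of $\Sigma$ through $y$.
Their ambient accelerations in the directions $e_i$ and $Te_i$ add up to $H\nu$ and
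$H\nu(y)$, respectively. Thus (\ref{dw}), (\ref{sizes}) and (\ref{normal}) give
$$
\nabla_iw=-t_iw/\sigma+O(d^2),\qquad\Delta w=-H\mu w+O(d).
$$
We also have $\nabla_i\nu=-\lambda_ie_i$ and, by the Codazzi equation,
$\Delta\nu=-|A|^2\nu+O(1)$. Since $|\lambda_i|\leq\mu/2\leq1/d$, it follows that
\begin{align*}
\nabla_i\sigma&=-2t_i+O(d^3),&
\Delta\sigma&=\frac2\sigma\sum_it_i^2-2H\mu\sigma+O(d^2),\\
\nabla_iu&=-(\mu+\lambda_i)t_i+O(d^2),&
\Delta u&=\frac2\sigma\sum_i\lambda_it_i^2-(H\mu+|A|^2)\mu\sigma+O(d).
\end{align*}
Now use $\sigma\nabla k=\nabla u-\mu\nabla\sigma$ and
$\sigma\Delta k=\Delta u-\mu\Delta\sigma-2\<\nabla k,\nabla\sigma\>$. We obtain
\be\label{gradk}
\nabla_ik=(\mu-\lambda_i)t_i/\sigma+O(1)
\ee
and
\be\label{lapk}
\Delta k+|A|^2\mu=H\mu^2+\frac{2}{\sigma^2}\sum_i(\mu-\lambda_i)t_i^2+O(1/d).
\ee

The last error is large when $y$ is close to $x$, but then so is the term before it.
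Indeed, put $\tau^2=\sum_it_i^2/\sigma^2$. The identity $|w|^2=\sum_it_i^2+u^2$ reads
$4/d^2=\tau^2+\mu^2$, so $1/d\leq\tau+\mu$. Since $\mu/2\leq\mu-\lambda_i\leq3\mu/2$, we
have from (\ref{lapk}) that
$$
\Delta k+|A|^2\mu\geq H\mu^2+\mu\tau^2-C(\tau+\mu)\geq H\mu^2+\mu\tau^2/2-C\mu,
$$
and from (\ref{gradk}) that $|\nabla k|^2\leq5\mu^2\tau^2+C$. Therefore
$$
\Delta k+|A|^2\mu\geq H\mu^2+\frac{|\nabla k|^2}{10\mu}-C\mu .
$$
As $\theta\leq1/10$, we conclude that (\ref{chain}) is at least $(1-\theta)Hf-C$. This
proves the claim.
\vspace{1ex}

Next we show that
\be\label{vol}
J:=\int_{\Sigma\cap B_{2r}(p)}f^{-1}\leq C\,\Vol(E\cap B_{3r}(p)).
\ee
Let $z=\exp_x(t\nu)$ with $x\in\Sigma$ and $0<t<1/(2f(x))$, so that $t<r/100$. If
$y\in\Sigma$ and $\mathrm{dist}(x,y)>r$, then $\mathrm{dist}(z,y)>t$. If
$0<\mathrm{dist}(x,y)\leq r$, then (\ref{hinge}) gives
$$
\mathrm{dist}(z,y)^2\geq t^2+|w|^2(1-t\,k(x,y)-Ct^2)>t^2 .
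$$
Hence $x$ is the unique point of $\Sigma$ nearest to $z$. The map $(x,t)\mapsto z$ is
therefore injective, and its image lies in $E$. Its Jacobian is $\det(I-tA+O(t^2))$, which
is at least $c$ because $t|A|\leq1/4$. The area formula gives (\ref{vol}).

Finally, let $\varphi$ be Lipschitz with compact support in $\Sigma\cap B_{2r}(p)$.
Stability gives
$$
0\leq Q(g\varphi)=\int g^2|\nabla\varphi|^2+\<\nabla g,\nabla(g\varphi^2)\>
-(|A|^2+\Ric_N(\nu))g^2\varphi^2 .
$$
Testing (\ref{claim}) with $g\varphi^2$ and writing $q=2-2\theta$, we obtain
$$
H\int f^{q+1}\varphi^2\leq C\int f^q\big(|\nabla\varphi|^2+r^{-2}\varphi^2\big).
$$
Take $\varphi=\psi^{q+2}$, where $0\leq\psi\leq1$ has compact support in $B_{2r}(p)$,
equals $1$ on $B_r(p)$ and satisfies $|\nabla\psi|\leq2/r$. The integral
$X=\int f^{q+1}\psi^{2q+4}$ is finite, and by H\"older's inequality
$$
HX\leq\frac{C}{r^2}\int f^q\psi^{2q+2}
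\leq\frac{C}{r^2}\,X^{\frac{q+1}{q+2}}J^{\frac1{q+2}} .
$$
A second use of H\"older's inequality gives
$$
\Area(\Sigma\cap B_r(p))\leq X^{\frac1{q+2}}J^{\frac{q+1}{q+2}}\leq\frac{CJ}{Hr^2},
$$
and the theorem follows from (\ref{vol}).\hfill$\square$
\vspace{2ex}

\noindent\emph{Proof of Theorem \ref{main}:}
We sort the points of $\Sigma$ by their radius of stability, as in the work of Song
\cite{So}. Write $V=\Vol(E)$, $I=\Ind(\Sigma)$ and $r_j=2^{-j}r_0$. Let $S_j$ be the set
of $x\in\Sigma$ for which $j\geq0$ is the least integer such that $\Sigma$ is stable in
$B_{2r_j}(x)$. Small pieces of $\Sigma$ are stable, so these sets cover $\Sigma$.

Choose a maximal $r_j$-separated subset $\{x_i\}$ of $S_j$. The balls $B_{r_j}(x_i)$
cover $S_j$, and each ball $B_{4r_j}(x_i)$ meets at most $C$ of the others. By Theorem
\ref{est},
$$
H\,\Area(S_j)\leq Cr_j^{-2}\sum_i\Vol(E\cap B_{3r_j}(x_i))\leq CVr_j^{-2}.
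$$
If $j\geq1$, then $\Sigma$ is unstable in each $B_{4r_j}(x_i)$. At most $I$ of these balls
can be pairwise disjoint, so there are at most $CI$ points $x_i$. The same estimate then
gives $H\,\Area(S_j)\leq CIr_j^{n-1}$. Hence
$$
H\,\Area(\Sigma)\leq CV+C\sum_{j\geq1}\min\{Vr_j^{-2},\,Ir_j^{n-1}\}.
$$
If $I=0$ we are done. Otherwise we split the sum at the radius $(V/I)^{1/(n+1)}$. Since
$n\geq2$, both parts are geometric series bounded by
$CV^{\frac{n-1}{n+1}}I^{\frac2{n+1}}$.\hfill$\square$
\vspace{2ex}

\noindent\emph{Proof of Theorem \ref{open}:}
Suppose that the inequality fails. Then we can choose $t>0$ with
$$
n^2K/4<t^2<s^2:=H^2/n-nK .
$$
If $\Sigma$ does not separate $N^{n+1}$, cut $N^{n+1}$ along $\Sigma$ and glue copies of
the result in a chain indexed by $\mathbb{Z}$. This gives a covering with the same
geometric bounds, in which $\Sigma$ has an isometric lift that separates. So we may assume
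that $\Sigma$ is an $H$-boundary.

Fix a point $o$ and let $\rho$ be the distance to $o$. By Theorem \ref{est}, the area of
$\Sigma\cap B_{r_0}(x)$ is bounded independently of $x$. A covering argument and Bishop's
volume comparison then give
$$
\Area(\Sigma\cap B_R(o))\leq C'(1+R)^{n+1}e^{n\sqrt K R},
$$
where $C'$ depends on $\Sigma$. Hence $e^{-t\rho}\in L^2(\Sigma)$.

We conclude with an argument going back to Brooks \cite{Br}. Let $0\leq\chi\leq1$ be
smooth, supported where $\Sigma$ is stable, and equal to $1$ outside a compact set. The
function $\varphi_j=\chi\min\{1,e^{j-t\rho}\}$ and its gradient are square integrable, so
$Q(\varphi_j)\geq0$ by approximation. Since $|A|^2+\Ric_N(\nu)\geq s^2$, we get
\be\label{brooks}
(s^2-t^2)\int_\Sigma\varphi_j^2\leq\int_\Sigma|\nabla\chi|^2+2t|\nabla\chi|<\infty .
\ee
Letting $j\to\infty$, we find that $\Sigma$ has finite area. On the other hand, by the
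monotonicity formula all balls $B_{r_0}(x)$ with $x\in\Sigma$ contain a definite amount of
area. As $\Sigma$ is unbounded, this is a contradiction.\hfill$\square$
\vspace{2ex}

For Theorem \ref{aniso} neither Simons' identity nor the inequality (\ref{claim}) is
available. Instead we cut $\Sigma$ by two-dimensional planes, as in the classical Crofton
formula for the total mean curvature. In each plane, nearly straight boundary arcs come
with alternating orientations, and their curvatures cancel. The following lemma makes this
precise. It can be seen as a local counterpart of the isoperimetric inequality for the
elastic energy in \cite{BH,FKN}. We write $D_R$ for the disc of radius $R$ about the origin.

\begin{lemma}\label{plane}
Let $\Omega\subset\R^2$ be an open set lying on exactly one side of its smooth properly
embedded boundary $\Gamma$. Let $T$ be a unit tangent of $\Gamma$ and $\kappa$ its curvature
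for the inner normal. Let $m$ be an even function on the unit circle and $\phi$ a function
with compact support in $D_1$, with $\|m\|_{C^1}\leq1$ and $\|\phi\|_{C^3}\leq1$. Then, for
an absolute constant $C$,
$$
\Big|\int_\Gamma\phi\,m(T)\kappa\Big|\leq C\Big(1+\int_{\Gamma\cap D_{10}}\kappa^2\Big).
$$
\end{lemma}

\proof Consider the finitely many components $\gamma$ of $\Gamma\cap D_{10}$ that meet
$\overline D_1$. Put $\beta=\int_\gamma|\kappa|$ and $e=\int_\gamma\kappa^2$. Integrating the
derivative of $\<x,T\>$ along $\gamma$ shows that its length is at most $20+10\beta$. Hence
$$
\beta^2\leq(20+10\beta)e .
$$
Call $\gamma$ \emph{bent} if $\beta\geq1/100$, and \emph{straight} otherwise. A bent component
has $1/100\leq\beta\leq Ce$. So the number $b$ of bent components, and their contribution to
the integral, are both at most $C\int_{\Gamma\cap D_{10}}\kappa^2$. A straight component has
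$\beta^2\leq21e$.

Parametrize a straight component by arclength from a point $p\in\overline D_1$, where its
tangent is $T$. It is defined for $|s|<9$ and satisfies $|\gamma(s)-p-sT|\leq|s|/100$. Rotate
the plane so that $T$ is horizontal for one of them. That one contains a graph over $[-7,7]$
lying in the strip $|x_2|\leq1.1$. Any other has $|T_2|<1/2$, since otherwise its arc
$|s|\leq5$ would cross this graph. It follows that the straight components
$\gamma_1,\dots,\gamma_l$ are graphs with slope at most $1$ over intervals containing
$[-1,1]$. We order them so that $-3\leq u_1<\dots<u_l\leq3$ on $[-1,1]$.

Put $\epsilon_i=1$ if $\Omega$ lies just above $\gamma_i$, and $\epsilon_i=-1$ otherwise.
Suppose that $\epsilon_i=\epsilon_{i+1}$. Take a segment in $\overline D_1$ from $\gamma_i$ to
$\gamma_{i+1}$ whose interior lies strictly between the two graphs. Near one end it is in
$\Omega$ and near the other it is outside $\overline\Omega$. So its interior meets a component,
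which must be bent. Since each $\gamma_j$ separates $D_{10}$, different values of $i$ give
different bent components. Thus at most $b$ consecutive pairs of signs agree, and
\be\label{signs}
|\epsilon_1+\dots+\epsilon_j|\leq1+b\quad\mbox{for all }j .
\ee

As $m$ is even, the contribution of $\gamma_i$ is $\epsilon_i\mathcal I(u_i)$, where
$$
\mathcal I(u)=\int_{-1}^1\phi(x,u)\,a(u')\,u''\,dx,\qquad
a(v)=\frac{1}{1+v^2}\,m\Big(\frac{(1,v)}{\sqrt{1+v^2}}\Big).
$$
Let $L_u$ be the $L^2$ projection of $u$ onto the affine functions on $[-1,1]$, and define
$$
\Lambda(u)=a(L_u')\int_{-1}^1u\,\big(\phi(x,L_u(x))\big)''\,dx .
$$
We have $\|u_i-L_{u_i}\|_{C^1}\leq C\int|u_i''|\leq C\beta(\gamma_i)$. Two integrations by parts
then give
$$
|\mathcal I(u_i)-\Lambda(u_i)|\leq C\beta(\gamma_i)^2\leq Ce(\gamma_i).
$$
On functions with $|u|\leq3$, the functional $\Lambda$ is bounded and Lipschitz for the $L^1$
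norm, because the coefficients of $L_u$ are bounded linear functionals on $L^1$. Since the
$u_i$ are ordered, $\sum_i\|u_{i+1}-u_i\|_{L^1}\leq12$. Summation by parts and (\ref{signs})
give $|\sum_i\epsilon_i\Lambda(u_i)|\leq C(1+b)$, and the lemma follows.\hfill$\square$
\vspace{2ex}

\noindent\emph{Proof of Theorem \ref{aniso}:}
Suppose that (\ref{delta}) holds outside a compact set. Constants now depend on $n$, $F$, $h$
and $\delta$. Being connected and properly embedded, $\Sigma$ bounds an open set $E$ into which
$\nu$ points.

The cosine transform is a bijection on smooth even functions on the sphere; see
\cite[\S3.5]{Sc}. Hence $F(v)=\frac12\int_{S^n}|\<v,\xi\>|m(\xi)\,d\xi$ for a smooth even
function $m$. Differentiating twice gives
\be\label{cos}
H_F=\int_{S^n\cap\nu^\perp}m(\xi)\<A\xi,\xi\>\,d\xi .
\ee

Fix a smooth $\phi\geq0$ with compact support in $B_1$ and equal to $1$ on $B_{1/2}$. Let $V$ be
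a two-dimensional linear subspace and $\nu_V$ the projection of $\nu$ onto $V$. Where
$\nu_V\neq0$, let $T_V$ be a unit vector in $V\cap\nu^\perp$. By Sard's theorem, $V+z$ is
transverse to $\Sigma$ for almost every $z\in V^\perp$. The boundary of $E\cap(V+z)$ then has
curvature $\kappa=\<AT_V,T_V\>/|\nu_V|$. The Jacobian of the projection $\Sigma\to V^\perp$ is
$|\nu_V|$. Applying Lemma \ref{plane} in the planes with $|z|<1$ and using the coarea formula,
we obtain
$$
\Big|\int_{\Sigma\cap\{\nu_V\neq0\}}\phi\,m(T_V)\<AT_V,T_V\>\Big|
\leq C+C\int_{\Sigma\cap B_{11}\cap\{\nu_V\neq0\}}\frac{|A|^2}{|\nu_V|}\cdot
$$
Now average over $V$. At a given point $\nu_V\neq0$ for almost every $V$, the line of $T_V$ is
uniformly distributed in $\nu^\perp$, and $1/|\nu_V|$ has a finite mean depending only on $n$.
By (\ref{cos}), the average of the integral on the left is a positive multiple of
$\int\phi H_F$. After a translation and a change of scale, we conclude that
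$$
h\,\Area(\Sigma\cap B_{\ell/2}(p))\leq C\ell^{n-1}+C\ell\int_{\Sigma\cap B_{11\ell}(p)}|A|^2
$$
for all $p$ and all $\ell>0$.

Write $a(x,r)=\Area(\Sigma\cap B_r(x))$. Let $B$ be a unit ball in which (\ref{delta}) holds, and
let $B_{3r}(x)\subset B$. Cover $B_r(x)$ by balls of radius $\ell/2$ with bounded overlap, where
$\ell=\varepsilon r^2$ and $\varepsilon\leq1/11$. By (\ref{delta}),
$\int_{B_{2r}(x)}|A|^2\leq Cr^{-2}a(x,3r)$. Therefore
\be\label{absorb}
r^3a(x,r)\leq C\varepsilon^{-2}+C\varepsilon(3r)^3a(x,3r).
\ee
The number $M=\sup\{r^3a(x,r):B_{10r}(x)\subset B\}$ is finite because $\Sigma$ is proper. Given a
ball $B_r(x)$ in this supremum, cover it by $C$ balls of radius $r/10$ centered in it, and apply
(\ref{absorb}) to each. This gives $M\leq C\varepsilon^{-2}+C\varepsilon M$. Choosing $\varepsilon$
small, we find $M\leq C$. Hence $\Sigma$ has polynomial area growth. Since $|A|\geq cH_F\geq ch$,
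the argument leading to (\ref{brooks}), with $t>0$ small, shows that $\Sigma$ has finite area.

To reach a contradiction, take $x\in\Sigma$ far from the origin, $r\leq1$ and $\varphi$ supported in
$B_r(x)$. The Michael--Simon inequality \cite{MS} and (\ref{delta}) give
$$
\|\varphi^2\|_{n/(n-1)}\leq C\int|\nabla\varphi^2|+|A|\varphi^2\leq C\|\varphi\|_2\|\nabla\varphi\|_2 .
$$
By H\"older's inequality, $\|\varphi\|_2\leq Ca(x,r)^{1/n}\|\nabla\varphi\|_2$. Using a cutoff function,
we see that $\Theta(r)=a(x,r)/r^n$ satisfies
$$
\Theta(r/2)\leq C\,\Theta(r)^{1+2/n}.
$$
If $\Theta(1)$ were small, iteration would give $\Theta(2^{-j})\to0$, which is impossible at a point of
$\Sigma$. Thus $a(x,1)\geq c$ for all such $x$. Since $\Sigma$ is unbounded, its area is infinite, and
this contradiction completes the proof.\hfill$\square$

\end{document}
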